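\documentclass[12pt]{amsart}

\usepackage[colorlinks=true]{hyperref}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{enumerate}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\newcommand{\B}{\mathrm{B}}
\newcommand{\mH}{\mathrm{H}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Pic}{\mathrm{Pic}}
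\newcommand{\pt}{\mathrm{pt}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\llpar}{(\!(}
\newcommand{\rrpar}{)\!)}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\makeatletter
\newcommand{\proofstep}[1]{%
  \par
  \addvspace{\medskipamount}
  \textit{#1\@addpunct{.}}\enspace\ignorespaces
}
\makeatother

\begin{document}
\title[Double loop groups]{Double loop groups: homotopy type and gerbal central extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic double loop group of a complex reductive group $G$ has the homotopy type of the group of continuous maps from the 2-torus to $G$, and we compute its higher central extensions by $\G_m$ over smooth test schemes. For simply-connected $G$ every gerbal central extension is the transgression of a unique multiplicative $\cK_3$-gerbe on $G$. Both results come from an Oka principle: for simply-connected $G$ the stack of algebraic $G$-bundles on any smooth affine surface has the homotopy type of the space of topological $G$-bundles.
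\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a connected complex reductive group. Two classical facts govern the geometry of its loop group $\L G$. The first, due to Quillen and Garland--Raghunathan \cite{GR}, \cite{Mi}, says that Laurent polynomial loops in $G$ have the same homotopy type as continuous loops. Teleman \cite{Te} extended it to maps from any smooth affine curve to a semisimple group. The second says that for simply-connected $G$ all central extensions of $\L G$ by $\G_m$ come from $G$: they are transgressions of the $\cK_2$-extensions classified by Brylinski and Deligne \cite{BrD}. In this paper we establish both facts for the double loop group $\L^2G=G\llpar t\rrpar\llpar s\rrpar$.

The two-variable counterpart of a Kac--Moody extension is an extension by the Picard stack $\B\G_m$, called a gerbal extension. Arkhipov--Kremnizer \cite{AK} and Frenkel--Zhu \cite{FZ} built one for $\GL_n$ out of determinants. For a general group examples are obtained by applying transgression \cite{KV} to the objects described by the following theorem \cite[Theorem 4.2]{Saf}.

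\begin{thm*}[Safronov]
If the derived group of $G$ is simply-connected, then the group $\mH^3(\B_\bullet G,\cK_3)$ of multiplicative $\cK_3$-gerbes on $G$ is isomorphic to the group of integral Weyl-invariant cubic forms on the cocharacter lattice.
\end{thm*}

This is a statement about $G$, and it does not say whether $\L^2G$ has other gerbal extensions. In one variable such questions are answered using the Schubert cells of the affine Grassmannian. In two variables there is no ind-projective Grassmannian, and to our knowledge even the homotopy type of the group has not been determined. We determine it as a special case of the following result (Theorem \ref{thm:oka}).

\begin{thm*}
Let $G$ be a simply-connected semisimple group and $U$ a smooth connected affine complex surface.
\begin{enumerate}
\item The stack of algebraic $G$-bundles on $U$ has the homotopy type of the space $\Map(U(\C),BG)$ of continuous maps.
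\item The inclusion of the ind-group $G(\cO(U))$ in $\Map(U(\C),G(\C))$ is a weak homotopy equivalence if $\CH_0(U)=0$. It is not one if $G\neq 1$ and a smooth compactification of $U$ has $p_g>0$.
\end{enumerate}
\end{thm*}

For surfaces not of general type the two cases in (2) cover all possibilities. Taking $U=\G_m^2$, we obtain the two-variable versions of the facts above (Theorems \ref{thm:homotopytype} and \ref{thm:main}).

\begin{thm*}
Let $G$ be a connected complex reductive group.
\begin{enumerate}
\item The groups $G(\C[t^{\pm1},s^{\pm1}])$ and $\L^2G$ have the homotopy type of the group $\Map(T^2,G(\C))$ of continuous maps from the 2-torus.
\item If $G$ is simply-connected, transgression is an isomorphism
\[\mH^3(\B_\bullet G,\cK_3)\cong \mH^3(\B_\bullet\L^2G,\G_m).\]
So gerbal central extensions of $\L^2G$ are classified by integral Weyl-invariant cubic forms. Its ordinary central extensions by $\G_m$ form the group $Q\otimes(\C^\times\times\Z^2)$, where $Q$ is the group of integral Weyl-invariant quadratic forms.
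\end{enumerate}
\end{thm*}

In fact we compute $\mH^m(\B_\bullet \L^2G,\G_m)$ for all $m$ and all reductive $G$ in terms of the cohomology of $\Map(T^2,BG)$ (Theorem \ref{thm:alldegrees}). Dimension two is the limit of the method and of the result: statement (1) is false in three variables.

We work over $\C$ and regard $\L^2G$ as a functor on \emph{smooth} affine schemes. Thus our classification does not see extensions that become trivial on all smooth families, such as those made from the Contou-Carr\`ere symbol with a principal unit.

The proof uses motivic homotopy theory. A simply-connected group carries no cohomology of weight less than two, and in weights at least $\dim U$ the Dold--Thom theorem shows that algebraic cocycles on $U$ account for all topological ones. For stable $K$-theory this principle is due to Friedlander, Haesemeyer and Walker \cite{FHW}. We apply it to $BG$ by resolving this space by infinite loop spaces. The idea of reducing unstable problems to $\bP^1$-stable ones by keeping track of weights is taken from Asok--Bachmann--Hopkins \cite{ABH}; we use the Goodwillie tower in place of their cellular Whitehead tower. The deepest inputs are theorems of Morel \cite{Mo2}, Levine \cite{Le1} and Bachmann--Yakerson \cite{BY}, \cite{Ba2}. The motivic description of loop groups in one variable is due to Bachmann \cite{Ba1}.

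Here is the plan. Section \ref{sect:stable} compares algebraic and topological mapping spectra, and Section \ref{sect:unstable} does the same for spaces. In Section \ref{sect:surfaces} we apply this to bundles on affine surfaces. Section \ref{sect:loops} gives the homotopy type of $\L^2G$ and the rational motive of its classifying space. The last section combines the two to classify the extensions.

\section{Realization of motivic spectra}
\label{sect:stable}

Presheaves take values in spaces, and sheaves are Nisnevich sheaves on smooth complex schemes unless we say otherwise. We write $\Lmot$ for motivic localization and
\[\sigma^\infty\colon \SHS\rightleftarrows\SH\colon\omega^\infty\]
for the adjunction between motivic $S^1$-spectra and $\bP^1$-spectra. Both functors preserve colimits. The symbol $\Sigma^\infty$ denotes the $S^1$-suspension spectrum. An object is \emph{$n$-connective} if its homotopy sheaves vanish in degrees less than $n$, and a map is $n$-connective if its fibers are.

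\subsection{Betti realization}

The realization of a presheaf $F$ is the space
\[|F|=\colim_{S\rightarrow F}S(\C).\]
This functor preserves colimits and finite products and inverts motivic equivalences \cite{DI}. It extends to colimit-preserving symmetric monoidal functors from $\SHS$ and $\SH$ to spectra, with $|\sigma^\infty E|=|E|$.

The same formula makes sense for a presheaf on all schemes of finite type. By \cite[Section 3]{Bl} the result does not change upon restriction to smooth schemes, and realization satisfies descent for proper surjections. In particular, an ind-scheme $\colim Y_n$ of ind-finite type realizes to $\colim Y_n(\C)$ with its usual topology. By the \emph{homotopy type} of a stack or of a group functor we mean its realization.

\begin{lm}
\label{lm:realization}
\leavevmode
\begin{enumerate}
\item Realization takes $n$-connective maps of sheaves to $n$-connective maps.
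\item It preserves fiber sequences of sheaves whose base is connected.
\item If $E\in\SHS$ is connective, then $|\Omega^\infty E|\cong\Omega^\infty|E|$.
\item Let $F'\subset F$ be a monomorphism of presheaves on schemes of finite type. Suppose that every section of $F$ lands in $F'$ after pullback along a proper surjection followed by a Nisnevich covering. Then $|F'|\cong|F|$.
\end{enumerate}
\end{lm}
\begin{proof}
The $n$-connective maps are generated under colimits, cobase change and composition by the projections $S^n\times S\rightarrow S$, which gives (1). In a fiber sequence $F\rightarrow E\rightarrow B$ with $B$ connected, $E$ and $B$ are the homotopy quotients of $F$ and of the point by the group $\Omega B$. Realization preserves groups, actions and homotopy quotients, which gives (2). It also preserves grouplike commutative monoids and their deloopings, which gives (3). For (4), realization factors through sheafification for the topology generated by the two kinds of coverings, and there the map is an isomorphism.
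\end{proof}

For a smooth scheme $U$ we put $F^U(S)=F(U\times S)$. Evaluation induces the \emph{comparison map}
\[\kappa\colon |F^U|\rightarrow\Map(U(\C),|F|).\]
We use the same notation for spectra.

\subsection{Effective spectra}

An object of $\SHS$ or $\SH$ is \emph{$q$-effective} if it lies in the localizing subcategory generated by the spectra $\G_m^{\wedge q}\wedge Z_+$ with $Z$ smooth. The same generators define a $t$-structure on this subcategory, which we call the $q$-effective $t$-structure. For $q=0$ we simply say effective. We will use the following results.

\begin{enumerate}[(E1)]
\item (Morel \cite{Mo1}, \cite{Mo2}.) Motivic localization of spectra preserves connectivity, and so does $\Omega_{\G_m}$. The homotopy sheaves of $E\in\SHS$ are strictly $\A^1$-invariant, so their sections are determined by their values at generic points.
\item (Levine \cite{Le1}.) The functor $\omega^\infty$ preserves $q$-effective objects for all $q\geq 0$.
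\item (Voevodsky \cite{V1}.) The fiber $\mathbf{I}$ of the unit map from the sphere spectrum to the motivic cohomology spectrum $\mH\Z$ is 1-effective.
\item (Bachmann \cite[Section 4]{Ba2}, building on \cite{BY}; here we use characteristic zero.) For $q\geq2$ the functor $\omega^\infty$ induces an equivalence between the hearts of the $q$-effective $t$-structures of $\SH$ and $\SHS$.
\end{enumerate}

The spectrum $\mathbf{I}$ is connective, since the map from Milnor--Witt to Milnor $K$-theory is surjective. Next, let $E\in\SHS$ be $m$-connective and let $\dim U\leq d$. For a field $F$ the scheme $U_F$ has Nisnevich cohomological dimension at most $d$. So (E1) shows that
\begin{equation}
\label{eq:bottom}
E^U\text{ is $(m-d)$-connective},\qquad \pi_{m-d}(E^U)(F)=\mH^d(U_F,\pi_mE).
\end{equation}

\begin{lm}
\label{lm:connectivity}
If an object of $\SHS$ or $\SH$ is connective and $q$-effective, then its realization is $q$-connective.
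\end{lm}
\begin{proof}
Consider the functor $\Omega^q_{\G_m}$, respectively $\Omega^q_{\G_m}\omega^\infty$, from $q$-effective objects to $\SHS$. It is conservative and left $t$-exact by the definition of the $q$-effective $t$-structure, and it is right $t$-exact by (E1). It sends our object to a connective spectrum. Hence the object is nonnegative for the $q$-effective $t$-structure, that is, it is built from the $\G_m^{\wedge q}\wedge Z_+$ by colimits and extensions. These realize to the $q$-connective spectra $S^q\wedge Z(\C)_+$.
\end{proof}

\begin{lm}
\label{lm:devissage}
Let $q\geq2$, and let $\Phi$ be a colimit-preserving functor from $q$-effective $S^1$-spectra to spectra or to $\SHS$. Suppose that $\Phi$ lowers connectivity by a bounded amount and that $\Phi(\omega^\infty\bE)=0$ for all $q$-effective $\bE\in\SH$. Then $\Phi=0$.
\end{lm}
\begin{proof}
It is enough to evaluate $\Phi$ on a generator $E=\G_m^{\wedge q}\wedge Z_+$. Take truncations in the $q$-effective $t$-structure. By (E4) the functor $\Phi$ kills the heart, so $\Phi(E)\cong\Phi(\tau_{\geq m}E)$ for all $m\geq 0$. Since $\tau_{\geq m}E$ is $m$-connective, $\Phi(E)$ is infinitely connective and hence zero.
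\end{proof}

\subsection{Mapping spectra}

The next statement is a form of the Dold--Thom theorem; compare \cite{Le2}.

\begin{prop}
\label{prop:doldthom}
For every effective $\bE\in\SH$ the counit induces an equivalence $|\omega^\infty\bE|\rightarrow|\bE|$.
\end{prop}
\begin{proof}
Both sides preserve colimits.

\proofstep{Step 1} Let $\bE=\mH\Z\wedge Z_+$ with $Z$ smooth and affine. By \cite{RO} and the cancellation theorem \cite{V2}, $\omega^\infty\bE$ is the motivic localization of the sheaf $\Z_{tr}(Z)$. This sheaf is the group completion of $\coprod_n\Sym^nZ$ by \cite[Theorem 6.8]{SV}. Realization commutes with group completion, so by the Dold--Thom theorem $|\omega^\infty\bE|$ is the free module on $Z(\C)$ over the integral Eilenberg--MacLane spectrum. The same holds for $|\bE|$, because $|\mH\Z|$ is the Eilenberg--MacLane spectrum \cite[Section 5]{Le2}. The counit is a module map compatible with the maps from $Z(\C)$, so it is an equivalence. Taking colimits, we obtain the claim for $\mH\Z\wedge\bE'$ with $\bE'$ any effective spectrum.

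\proofstep{Step 2} Let $\bE$ be the suspension spectrum of $Z_+$. The cofiber of $\mathbf{I}^{\wedge (n+1)}\wedge\bE\rightarrow\mathbf{I}^{\wedge n}\wedge\bE$ is covered by Step 1. So the cofiber of the counit is the same for $\bE$ as for $\bE_n=\mathbf{I}^{\wedge n}\wedge\bE$. Both $\bE_n$ and $\omega^\infty\bE_n$ are connective and $n$-effective, by (E3) and (E2). By Lemma \ref{lm:connectivity} the cofiber is $n$-connective for every $n$, so it vanishes.
\end{proof}

\begin{prop}
\label{prop:stable}
Let $q\geq2$, let $E\in\SHS$ be $q$-effective and let $U$ be smooth of dimension $d\leq q$. Then $\kappa\colon|E^U|\rightarrow\Map(U(\C),|E|)$ is an equivalence.
\end{prop}
\begin{proof}
The cofiber of $\kappa$ is a colimit-preserving functor of $E$. It lowers connectivity by a bounded amount, by \eqref{eq:bottom} and since $U(\C)$ has the homotopy type of a finite complex. By Lemma \ref{lm:devissage} we may assume that $E=\omega^\infty\bE$ with $\bE$ a $q$-effective $\bP^1$-spectrum.

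Compactify $U$ by a strict normal crossing divisor. By purity, the spectrum of $U_+$ is a finite extension of shifts of Thom spectra of vector bundles $N$ over smooth proper schemes $Z$ with $\dim Z+\operatorname{rk}N\leq d$. The dual of such a Thom spectrum is the Thom spectrum of the virtual bundle $-T_Z-N$, whose rank is at least $-d$. Therefore $U_+$ is dualizable in $\SH$ and $\bE^U=(U_+)^\vee\wedge\bE$ is effective.

We have $E^U=\omega^\infty(\bE^U)$, and the counits give a commutative square
\[
\xymatrix{
|\omega^\infty(\bE^U)| \ar[r]^-{\kappa} \ar[d] & \Map(U(\C),|\omega^\infty\bE|) \ar[d] \\
|\bE^U| \ar[r]^-{\kappa} & \Map(U(\C),|\bE|).
}
\]
The vertical maps are equivalences by Proposition \ref{prop:doldthom}. The bottom map is an equivalence because a symmetric monoidal functor preserves duals.
\end{proof}

\subsection{Rational motives}

Let $\DM$ be the category of effective motives over $\C$ with rational coefficients. The forgetful functor $\DM\rightarrow\SHS$ preserves colimits and connectivity. It is fully faithful, since rational motives with transfers agree with rational \'etale motives without transfers \cite[Th\'eor\`eme B.1]{Ay}. We regard $\DM$ as a subcategory of $\SHS$ and denote by $M$ the left adjoint of the inclusion, which is symmetric monoidal. For a presheaf $F$ we abbreviate $M(\Sigma^\infty F_+)$ to $M(F)$.

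\begin{lm}
\label{lm:rational}
If $E\in\SHS$ is 2-effective, then $E\otimes\Q\rightarrow M(E)$ is an equivalence.
\end{lm}
\begin{proof}
Since $-1$ is a square in $\C$, every rational $\bP^1$-spectrum is a module over motivic cohomology, by a theorem of Morel \cite[Section 16.2]{CD}. So $(\omega^\infty\bE)\otimes\Q$ lies in $\DM$ for all $\bE$. Now apply Lemma \ref{lm:devissage} to the cofiber of the map.
\end{proof}

Let $V\in\DM$ be 1-connective. Then $\Sigma^\infty(\Omega^\infty V)_+\otimes\Q$ is the symmetric algebra on $V$ in $\SHS$. Indeed, the diagonal gives a natural map to this symmetric algebra, and on stalks it is an equivalence by the computation of the rational homology of Eilenberg--MacLane spaces. Applying $M$, we get an isomorphism in $\DM$
\begin{equation}
\label{eq:sym}
M(\Omega^\infty V)\cong\Sym(V).
\end{equation}

\section{Realization of mapping spaces}
\label{sect:unstable}

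We need two unstable results of Morel \cite[Chapter 6]{Mo2}; see also \cite[Section 2]{AWW}. The functor $\Lmot$ preserves connectivity of pointed sheaves, and it preserves fiber sequences of sheaves with simply-connected base. It follows that $\Lmot$ commutes with $\Omega^\infty$ on 2-connective sheaves of spectra.

\begin{thm}
\label{thm:unstable}
Let $n\geq2$, and let $\cX$ be a pointed $n$-connective motivic space such that $\Sigma^\infty\cX$ is $n$-effective. For every smooth scheme $U$ of dimension at most $n$ the map
\[\kappa\colon|\cX^U|\rightarrow\Map(U(\C),|\cX|)\]
is an equivalence. Moreover, $\pi_0(\cX^U)\cong\pi_0((\Sigma^\infty\cX)^U)$.
\end{thm}
\begin{proof}
We use the Goodwillie tower of the identity functor of pointed spaces \cite{Go}, \cite{Jo}, \cite{AM}. It consists of functors $P_r$ commuting with filtered colimits, with $P_0=\pt$, and natural fiber sequences
\[P_r(Y)\rightarrow P_{r-1}(Y)\rightarrow\Omega^\infty\Sigma(\partial_r\wedge(\Sigma^\infty Y)^{\wedge r})_{h\Sigma_r}.\]
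Here $\partial_r$ is a spectrum with an action of $\Sigma_r$ whose underlying spectrum is a wedge of $(r-1)!$ copies of $S^{1-r}$. If $Y$ is simply-connected, then $Y\rightarrow P_r(Y)$ is at least $r$-connective.

\proofstep{Step 1} Apply these functors to the sections of $\cX$, sheafify, and then apply $\Lmot$. The stalks of $\cX$ are $n$-connective, so all the sheaves involved are simply-connected. By Morel's results we obtain a tower of motivic spaces $\cX_r$ under $\cX$, with $\cX_0=\pt$, such that $\cX\rightarrow\cX_r$ is $r$-connective, together with fiber sequences
\[\cX_r\rightarrow\cX_{r-1}\rightarrow K_r=\Omega^\infty\Sigma E_r,\qquad E_r=(\partial_r\wedge(\Sigma^\infty\cX)^{\wedge r})_{h\Sigma_r}\in\SHS.\]
The spectrum $E_r$ is $n$-effective, because $n$-effective spectra are closed under smash products and colimits. It is $(r(n-1)+1)$-connective. By \eqref{eq:bottom} the spectrum $\Sigma E_r^U$ is $((r-1)(n-1)+1)$-connective, and in particular $r$-connective.

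\proofstep{Step 2} The comparison map is an equivalence for each $K_r$, by Proposition \ref{prop:stable} and Lemma \ref{lm:realization}(3). The sheaves $K_r$ and $K_r^U$ are connected. So Lemma \ref{lm:realization}(2) shows that both rows of
\[
\xymatrix@C-0.5pc{
|\cX_r^U| \ar[r] \ar[d] & |\cX_{r-1}^U| \ar[r] \ar[d] & |K_r^U| \ar[d] \\
\Map(U(\C),|\cX_r|) \ar[r] & \Map(U(\C),|\cX_{r-1}|) \ar[r] & \Map(U(\C),|K_r|)
}
\]
are fiber sequences. By induction the comparison map is an equivalence for each $\cX_r$.

\proofstep{Step 3} We claim that $\cX^U\rightarrow\cX_r^U$ is $r$-connective. The map $\cX_j^U\rightarrow\cX_{j-1}^U$ is a pullback of $\pt\rightarrow K_j^U$, so it is $(j-1)$-connective. Hence $\cX_j^U\rightarrow\cX_r^U$ is $r$-connective for all $j\geq r$. Now fix a smooth scheme $S$. For $S'$ \'etale over $S$ the Nisnevich cohomological dimension of $U\times S'$ is bounded. So on the small site of $S$ the map $\cX^U\rightarrow\cX_j^U$ is $r$-connective for large $j$. This proves the claim.

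By Lemma \ref{lm:realization}(1) the maps $|\cX^U|\rightarrow|\cX_r^U|$ and $|\cX|\rightarrow|\cX_r|$ are $r$-connective. Since $U(\C)$ has the homotopy type of a finite complex, the first assertion follows from Step 2 by letting $r$ grow. The second is the claim for $r=1$, as $\cX_1=\Omega^\infty\Sigma^\infty\cX$.
\end{proof}

\section{Bundles on affine surfaces}
\label{sect:surfaces}

For a connected reductive group $G$ let $\B_\bullet G$ be the bar construction and $\cB G=\Lmot\B_\bullet G$. Its realization is the classifying space $BG$ of the Lie group $G(\C)$. We denote by $H$ a maximal torus, by $X$ its character lattice and by $W$ the Weyl group.

Write $\Sing$ for the singular construction with respect to $\A^1$, and $\B_{\mathrm{Nis}}G$ for the stack of Nisnevich locally trivial $G$-torsors. We recall the affine representability theorem \cite{AHW}.

\begin{thm}[Asok--Hoyois--Wendt]
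\label{thm:ahw}
Let $A$ be a smooth $\C$-algebra. Every Nisnevich locally trivial $G$-torsor over $A[x]$ is pulled back from $A$. The maps $\Sing(\B_{\mathrm{Nis}}G)\rightarrow\cB G$ and $\Sing(G)\rightarrow\Omega\cB G$ induce equivalences on sections over $A$, and $\pi_0(\cB G(A))=\mH^1_{\mathrm{Nis}}(A,G)$.
\end{thm}

In the rest of this section $G$ is semisimple and simply-connected.

\subsection{The weight of $\cB G$}

The following proposition is the reason that the results hold in dimension two.

\begin{prop}
\label{prop:effective}
The space $\cB G$ is simply-connected and $\Sigma^\infty\cB G$ is 2-effective.
\end{prop}
\begin{proof}
Over any field the group $G$ is generated by its root subgroups. So $\Lmot G$ is connected by \cite[Lemma 6.1.3]{Mo1}, and $\cB G$ is simply-connected. The spectrum $\Sigma^\infty\cB G$ is a colimit of the spectra $\Sigma^\infty G^{\times p}$, which are sums of smash powers of $\Sigma^\infty G$. It therefore suffices to show that $\Sigma^\infty G$ is 2-effective.

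Call a map of smooth schemes \emph{negligible} if the cofiber of the induced map of suspension spectra is 2-effective. By stratification and purity, an open immersion is negligible if its complement has codimension at least two.

Let $N^\pm$ be opposite maximal unipotent subgroups normalized by $H$. The fundamental weights $\omega_1,\dots,\omega_l$ form a basis of $X$. Let
\[\Delta=(\Delta_1,\dots,\Delta_l)\colon G\rightarrow\A^l,\qquad \Delta_i(u^-hu^+)=\omega_i(h),\]
be the highest weight matrix coefficients of the fundamental representations. We must show that $\Delta$ is negligible.

Let $G'\subset G$ be the union of the big cell $C_0=N^-HN^+$ and the cells $C_i=N^-H\dot{s}_iN^+$ of codimension one, where $\dot s_i$ is taken in the $i$-th root subgroup $\SL_2$. Let $V\subset\A^l$ be the union of $V_0=\G_m^l$ and the loci $V_i\cong\G_m^{l-1}$ where exactly the $i$-th coordinate vanishes. Both open immersions are negligible, so it is enough to treat $\Delta\colon G'\rightarrow V$.

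The map $C_0\rightarrow V_0$ is an $\A^1$-equivalence. The function $\Delta_i$ vanishes to first order along $C_i$, since it restricts to a matrix entry on the $i$-th subgroup $\SL_2$. For $j\neq i$ we have $\Delta_j(u^-h\dot s_iu^+)=\omega_j(h)$. Hence $C_i$ is the transverse preimage of $V_i$, and $C_i\rightarrow V_i$ is $\A^1$-equivalent to the projection $\G_m\times V_i\rightarrow V_i$. The cofiber of this projection is stably 1-effective. By purity, $G'/C_0\rightarrow V/V_0$ is the wedge of the maps $\bP^1\wedge C_{i+}\rightarrow\bP^1\wedge V_{i+}$, so its cofiber is 2-effective.
\end{proof}

\subsection{The Oka principle}

Let $U$ be a smooth connected affine surface. Denote by $\Bun_G(U)$ the stack whose $S$-points are all $G$-torsors on $U\times S$. The functor $G^U$ is an ind-affine group with $\C$-points $G(\cO(U))$. We write $p_g(U)$ for the geometric genus of a smooth compactification $\bar U$.

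\begin{thm}
\label{thm:oka}
Let $G$ be a simply-connected semisimple group.
\begin{enumerate}
\item The map $|\Bun_G(U)|\rightarrow\Map(U(\C),BG)$ is an equivalence.
\item If $\CH_0(U)=0$, then $|G^U|\rightarrow\Map(U(\C),G(\C))$ is an equivalence.
\item If $p_g(U)>0$ and $G\neq1$, then the latter map is not surjective on $\pi_1$.
\end{enumerate}
\end{thm}
\begin{proof}
\leavevmode
\proofstep{Part (1)} Let $\Bun'\subset\Bun_G(U)$ be the subfunctor of torsors that are Nisnevich locally trivial on $U\times S$. By Theorem \ref{thm:ahw} the map $\Bun'\rightarrow(\cB G)^U$ is a motivic equivalence. By Proposition \ref{prop:effective} we can apply Theorem \ref{thm:unstable} with $n=2$, which gives $|\Bun'|\cong\Map(U(\C),BG)$.

Now take any torsor on $U\times S$, with $S$ of finite type. Let $F$ be the function field of an irreducible component of $S$. By the theorem of de Jong, He and Starr \cite{dJHS}, every $G$-torsor over the function field of the surface $U_{\bar F}$ is trivial. So our torsor is generically trivial on $U_{F'}$ for a finite extension $F'/F$. By resolution of singularities there is a proper surjection $S'\rightarrow S$ with $S'$ smooth such that the torsor is generically trivial on $U\times S'$. It is then Zariski locally trivial by \cite{CTO}. Lemma \ref{lm:realization}(4) gives $|\Bun'|\cong|\Bun_G(U)|$.

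\proofstep{Part (2)} Let $\cA=\pi_0((\cB G)^U)$. By Theorem \ref{thm:unstable}, the Hurewicz theorem and \eqref{eq:bottom}, $\cA$ is a strictly $\A^1$-invariant sheaf with
\[\cA(F)=\mH^2(U_F,\pi_2\cB G).\]
By Morel and Sawant \cite{MS}, $\pi_2\cB G$ is a product of copies of the Milnor and Milnor--Witt sheaves $\cK_2^M$ and $\cK_2^{MW}$. If $F$ is algebraically closed, the group $\mH^2(U_F,-)$ equals $\CH_0(U_F)$ for both sheaves, because the fundamental ideal of the Witt ring of $F$ vanishes.

This Chow group is zero. Indeed, $U$ is defined over a finitely generated subfield $k\subset\C$. A zero-cycle on $U_F$ is defined over the algebraic closure $k'$ of a finitely generated extension of $k$, and $k'$ embeds in $\C$ over $k$. The map $\CH_0(U_{k'})\rightarrow\CH_0(U)=0$ is injective because $k'$ is algebraically closed.

Take again a torsor on $U\times S$. As in Part (1), we can choose $S'\rightarrow S$ so that the torsor lies in $\Bun'(S')$ and, in addition, its class in $\cA(S')$ vanishes at the generic points. Then this class is zero. By Theorem \ref{thm:ahw} the torsor becomes trivial on $U\times S''$ for a Nisnevich covering $S''\rightarrow S'$.

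The subfunctor of trivial torsors is $\B_\bullet G^U$. So Lemma \ref{lm:realization}(4) and Part (1) give $B|G^U|\cong\Map(U(\C),BG)$, and it remains to take loops.

\proofstep{Part (3)} Choose a nonzero class $x\in\mH^3(G,\Q)$; it has Hodge type $(2,2)$. The slant product with $\ev^*x$ defines a map
\[\pi_1\Map(U(\C),G(\C))\rightarrow\mH^2(U,\Q).\]
The space $U(\C)$ is homotopy equivalent to a 2-dimensional complex and $G(\C)$ is 2-connected. So the source is $\mH^2(U,\pi_3G)$ and the image spans the target.

On the other hand, a loop in $G^U$ lies in a closed subscheme $Y$ of finite type. The slant product is a morphism of mixed Hodge structures $\mH_1(Y)\rightarrow\mH^2(U)(2)$, and $\mH_1(Y)=F^{-1}\mH_1(Y)$. Hence the image of $\pi_1|G^U|$ lies in $F^1\mH^2(U)$. This is a proper subspace, since the quotient is $\mH^2(\bar U,\cO)\neq0$.
\end{proof}

\begin{remark}
Suppose that $p_g(U)=0$ and that $\bar U$ is not of general type. By \cite{BKL} the zero-cycles of degree zero on $\bar U$ are identified with the points of its Albanese variety. The boundary $\bar U\setminus U$ supports an ample divisor, so it generates the Albanese variety and $\CH_0(U)=0$. For such surfaces the Oka principle for $G^U$ is therefore equivalent to $p_g=0$. Bloch's conjecture implies the same for all surfaces.
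\end{remark}

\section{Double loop groups}
\label{sect:loops}

From now on $G$ is any connected reductive group and $U=\G_m^2$, with coordinates $t$ and $s$. On a smooth $\C$-algebra $R$ we have
\[G^U(R)=G(R[t^{\pm1},s^{\pm1}]),\qquad \L^2G(R)=G(R\llpar t\rrpar\llpar s\rrpar).\]

\subsection{Laurent series}

We first show that these two groups have the same motivic homotopy type. For one variable compare \cite{Ba1}.

\begin{lm}
\label{lm:factorization}
For a regular $\C$-algebra $A$ we have $G(A\llpar x\rrpar)=G(A[x^{\pm1}])\,G(A[[x]])$.
\end{lm}
\begin{proof}
Use $g\in G(A\llpar x\rrpar)$ to glue the trivial torsors over $A[x^{\pm1}]$ and $A[[x]]$ to a torsor over $A[x]$. It is trivial on the loci $x\neq0$ and $x=0$, so it is Nisnevich locally trivial by Hensel's lemma. By Popescu's theorem $A$ is a filtered colimit of smooth algebras, so by Theorem \ref{thm:ahw} the torsor is pulled back from $A$. Being trivial at $x=0$, it is trivial. A trivialization gives the factorization of $g$.
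\end{proof}

\begin{prop}
\label{prop:laurent}
The inclusion $G^U\rightarrow\L^2G$ is a motivic equivalence.
\end{prop}
\begin{proof}
Factor the inclusion of rings as
\[R[t^{\pm1},s^{\pm1}]\subset R\llpar t\rrpar[s^{\pm1}]\subset R\llpar t\rrpar\llpar s\rrpar.\]
Each step has the form $A[x^{\pm1}]\subset A'[x^{-1}]$, where $A$ is regular and
\[A[x]\subset A'\subset A[[x]],\qquad A'=A'[x^{-1}]\cap A[[x]].\]
In the first step $(A,x,A')=(R[s^{\pm1}],t,R[[t]][s^{\pm1}])$, and in the second $(A,x,A')=(R\llpar t\rrpar,s,R\llpar t\rrpar[[s]])$.

Let $g\in G(A'[x^{-1}])$ and write $g=g_1g_2$ as in Lemma \ref{lm:factorization}. Then $g_2$ has coordinates both in $A'[x^{-1}]$ and in $A[[x]]$, so $g_2\in G(A')$. Also $A[x^{\pm1}]\cap A'=A[x]$. Thus, as a presheaf in $R$,
\[G(A'[x^{-1}])=G(A[x^{\pm1}])\times^{G(A[x])}G(A').\]
The action is free, so this is a homotopy quotient. It therefore suffices to show that $G(A[x])\rightarrow G(A')$ is a motivic equivalence. The substitution $x\mapsto yx$ maps the ring $A'$ attached to $R$ to the one attached to $R[y]$. It gives an $\A^1$-deformation retraction of $G(A')$ onto $G(A)$, and likewise for $G(A[x])$.
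\end{proof}

\subsection{The homotopy type}

\begin{thm}
\label{thm:homotopytype}
For every connected reductive group $G$ there are equivalences
\[|\L^2G|\xleftarrow{\ \sim\ }|G^U|\xrightarrow{\ \sim\ }\Map(T^2,G(\C)).\]
\end{thm}
\begin{proof}
The left map is handled by Proposition \ref{prop:laurent}. The right map is an equivalence for simply-connected semisimple groups by Theorem \ref{thm:oka}(2). It is also one for tori, since $\G_m^U=\G_m\times\Z^2$ on smooth schemes. A group with simply-connected derived group is, as a variety, the product of its derived group and a torus, so the claim holds for it too.

In general choose a central extension $1\rightarrow Z\rightarrow\tilde G\rightarrow G\rightarrow1$, where $Z$ is a torus and $\tilde G$ has simply-connected derived group. For smooth $S$ we have $\Pic(U\times S)=\Pic(S)$, so $G^U$ is the sheaf quotient of $\tilde G^U$ by $Z^U$. Similarly, $\Map(T^2,G(\C))$ is the quotient of $\Map(T^2,\tilde G(\C))$ by $\Map(T^2,Z(\C))$. Here the quotient map is surjective because $[T^2,G(\C)]=\Hom(\Z^2,\pi_1G)$ and $\pi_1\tilde G\rightarrow\pi_1G$ is onto. Since realization preserves homotopy quotients, the claim follows.
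\end{proof}

Let $\cX$ be a simply-connected motivic space. The fibration $\cX^{\G_m}\rightarrow\cX$ has a section and its fiber is $\Omega_{\G_m}\cX$. By \cite[Theorem 6.13]{Mo2} it follows that $\cX^{\G_m}$ is simply-connected and
\begin{equation}
\label{eq:contraction}
\pi_j(\cX^{\G_m})=\pi_j\cX\oplus(\pi_j\cX)_{-1},
\end{equation}
where $(-)_{-1}$ is the contraction, an exact functor commuting with $\otimes\,\Q$. Hence for simply-connected $G$ the space $(\cB G)^{\G_m^n}$ is simply-connected for all $n$. By Theorem \ref{thm:ahw} the group $G^{\G_m^n}$ is motivically equivalent to its loop space. Taking bar constructions, we get
\begin{equation}
\label{eq:deloop}
\Lmot\B_\bullet G^{\G_m^n}\cong(\cB G)^{\G_m^n}.
\end{equation}

\begin{remark}
In particular, $|G^{\G_m^3}|$ is connected, whereas $\pi_0\Map(T^3,G(\C))=\pi_3G$. So Theorem \ref{thm:homotopytype} fails in three variables for every nontrivial simply-connected $G$.
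\end{remark}

\subsection{The rational motive}

Let $p_1,\dots,p_l$ be homogeneous generators of $\Sym(X\otimes\Q)^W$, of degrees $d_1,\dots,d_l$. They are rational polynomials in the Chern classes of representations, so they lift to motivic classes $p_i\in\mH^{2d_i}(\B_\bullet G,\Q(d_i))$. Together these define a map
\[p\colon\cB G\rightarrow P=\Omega^\infty V,\qquad V=\bigoplus_i\Q(d_i)[2d_i].\]
By the cancellation theorem
\[V^U=\bigoplus_i\Big(\Q(d_i)[2d_i]\oplus\Q(d_i-1)[2d_i-1]^{\oplus2}\oplus\Q(d_i-2)[2d_i-2]\Big),\]
where the last summand is omitted when $d_i=1$. The map $p$ induces a map $\B_\bullet G^U\rightarrow P^U=\Omega^\infty(V^U)$. Its components are the K\"unneth components of the classes $\ev^*p_i$.

\begin{prop}
\label{prop:motive}
The induced map $M(\B_\bullet G^U)\rightarrow M(P^U)\cong\Sym(V^U)$ is an isomorphism.
\end{prop}
\begin{proof}
We proceed in four steps.

\proofstep{Step 1} The map $M(\cB G)\rightarrow M(P)=\Sym(V)$ is an isomorphism.

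This is the usual Leray--Hirsch argument. Choose a homogeneous basis $b_w$ of $\Sym(X\otimes\Q)$ over its invariants, of degrees $e_w$, containing $1$. It maps to a basis of the rational Chow ring of the flag variety. Up to motivic equivalence, $\B_\bullet H$ is the bar construction of $G$ acting on the flag variety. Arguing in each simplicial degree, we see that the first map in
\[M(\B_\bullet H)\rightarrow\bigoplus_wM(\cB G)(e_w)[2e_w]\rightarrow\bigoplus_w\Sym(V)(e_w)[2e_w]\]
is an isomorphism. The composite is given by the products of the $b_w$ with monomials in the $p_i$. These form a basis of the Chow ring of $\B_\bullet H\simeq(\bP^\infty)^l$, so the composite is an isomorphism as well.

\proofstep{Step 2} If $G$ is simply-connected, then $\pi_j(\cB G)\otimes\Q\cong\pi_jP$ for all $j$.

All $d_i$ are at least 2, so $P$ is simply-connected and $V$ is 2-effective by (E2). Then $\Sigma^\infty P\otimes\Q$, being a sum of symmetric powers of $V$, is 2-effective. So is $\Sigma^\infty\cB G$. By Lemma \ref{lm:rational} and Step 1, the map $\Sigma^\infty p\otimes\Q$ is an equivalence in $\SHS$.

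Suppose that the relative homotopy sheaf $\pi_j(P,\cB G)\otimes\Q$ is nonzero, with $j$ minimal. By the rational Hurewicz theorem on stalks, it is the lowest nonzero homology sheaf of the cone $C$ of the map of rational chains, formed before motivic localization. This sheaf is strictly $\A^1$-invariant. Hence $C$ has a nonzero map to an $\A^1$-local object, although its localization is zero. This is a contradiction.

\proofstep{Step 3} The proposition holds if $G$ is simply-connected or a torus.

In the first case, Step 2 and \eqref{eq:contraction} show that $(\cB G)^U\rightarrow P^U$ is a map of simply-connected sheaves inducing isomorphisms on rational homotopy sheaves. So it induces isomorphisms on rational homology sheaves, and hence on motives. We conclude by \eqref{eq:deloop} and \eqref{eq:sym}. For $G=\G_m$ the map is $\B_\bullet(\G_m\times\Z^2)\rightarrow\B_\bullet((\G_m\times\Z^2)\otimes\Q)$, which is also an isomorphism on rational homology sheaves. The claim is compatible with products and does not depend on the choice of the generators $p_i$.

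\proofstep{Step 4} In general, let $G'\rightarrow G$ be a central isogeny with kernel $\mu$, where $G'$ is the product of a simply-connected group and a torus. The two groups have the same $V$. There is an exact sequence of \'etale sheaves of groups
\[1\rightarrow\mu\rightarrow G'^U\rightarrow G^U\rightarrow\mH^1_{\text{\'et}}(U,\mu)\]
whose outer terms are finite and constant. Rational motives satisfy \'etale descent. Hence $M(\B_\bullet G^U)$ is the object of coinvariants for a finite group acting on $M(\B_\bullet(G'^U/\mu))=M(\B_\bullet G'^U)$. So the first map in
\[M(\B_\bullet G'^U)\rightarrow M(\B_\bullet G^U)\rightarrow\Sym(V^U)\]
is a split epimorphism. The composite is an isomorphism by Step 3, and therefore both maps are isomorphisms.
\end{proof}

\section{Central extensions of double loop groups}
\label{sect:extensions}

We write $\mH^m(\B_\bullet\L^2G,\G_m)$ for cohomology in the big \'etale site of smooth complex schemes. For $m=2$ it classifies central extensions of $\L^2G$ by $\G_m$. For $m=3$ it classifies multiplicative $\G_m$-gerbes, that is, gerbal central extensions (see \cite[Section 4.1]{Saf}). \'Etale cohomology with coefficients in $\G_m$ is $\A^1$-invariant on smooth complex schemes. So by Proposition \ref{prop:laurent} we may replace $\L^2G$ by $G^U$.

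\subsection{Extensions of all degrees}

Let $\cM$ be the component of the trivial bundle in $\Map(T^2,BG)$. By Theorem \ref{thm:homotopytype} it is the realization of $\B_\bullet\L^2G$.

Let $\gamma$ run through the point, the two coordinate circles $a$ and $b$, and the torus $T^2$. For $x\in\mH^\bullet(BG)$ write $\int_\gamma x\in\mH^\bullet(\cM)$ for the integral of $\ev^*x$ over $\gamma$. As in \cite{AB}, the ring $\mH^\bullet(\cM,\Q)$ is freely generated by the classes $\int_\gamma p_i$ of positive degree. We give $\int_\gamma p_i$ the \emph{weight} $d_i-\dim\gamma$. Let $\mH^m_w\subset\mH^m(\cM,\Q)$ be the span of the monomials of weight $w$, and let $\mH^m(\cM,\Z)_1$ be the preimage of $\mH^m_1$ in integral cohomology.

The exponential sequence attaches to each element of $\mH^m(\B_\bullet\L^2G,\G_m)$ a \emph{topological class} in $\mH^{m+1}(\cM,\Z)$.

\begin{thm}
\label{thm:alldegrees}
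For every connected reductive group $G$ and every $m$ the topological class fits into an exact sequence
\[0\rightarrow D^m\rightarrow\mH^m(\B_\bullet\L^2G,\G_m)\rightarrow\mH^{m+1}(\cM,\Z)_1\rightarrow0.\]
The kernel is a divisible group given by an extension
\[0\rightarrow\frac{\mH^m(\cM,\Q)}{\mH^m(\cM,\Z)+\mH^m_1}\rightarrow D^m\rightarrow\mH^m_0\otimes\C^\times\rightarrow0.\]
\end{thm}
\begin{proof}
For a smooth scheme $S$ consider the map $\RG_{\text{\'et}}(S,\G_m)[-1]\rightarrow\RG(S(\C),\Z)$. By the Kummer sequence and Artin's comparison theorem, it is an isomorphism modulo every positive integer. So the square formed by this map and its rationalization is homotopy cartesian. The rationalization of the source is the motivic complex $\RG(S,\Q(1))$. Passing to the limit over $S\rightarrow\B_\bullet G^U$, we obtain a homotopy cartesian square
\[
\xymatrix{
\RG(\B_\bullet G^U,\G_m)[-1] \ar[r] \ar[d] & \RG(\B_\bullet G^U,\Q(1)) \ar[d] \\
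\RG(\cM,\Z) \ar[r] & \RG(\cM,\Q).
}
\]

By Proposition \ref{prop:motive} the motive of $\B_\bullet G^U$ is a direct sum with one summand $\Q(w)[n]$ for each monomial of weight $w$ and degree $n$. There are no maps from $\Q(w)$ to shifts of $\Q(1)$ for $w\geq2$. For $w=1$ the only maps are the scalars, and for $w=0$ they form the group $\mH^1(\C,\Q(1))=\C^\times\otimes\Q$. Therefore
\[\mH^{n}(\B_\bullet G^U,\Q(1))=\mH^n_1\oplus(\mH^{n-1}_0\otimes\C^\times).\]
The map to $\mH^n(\cM,\Q)$ is the inclusion on the first summand. It is zero on the second, because it is multiplicative and $\mH^1(\pt,\Q)=0$. The theorem is now the Mayer--Vietoris sequence of the square.
\end{proof}

\subsection{Topology in low degrees}

Let $G$ be simply-connected. Put $Q=\Sym^2(X)^W$. Restriction to the maximal torus identifies $Q$ with $\mH^4(BG,\Z)=\Hom(\pi_4BG,\Z)$.

Among the simple simply-connected groups only $\SL_n$ with $n\geq3$ has a cubic invariant. The group $\Sym^3(X)^W$ of integral invariant cubic forms has a basis indexed by the factors of $G$ of this type. It consists of the third Chern classes $c_3$ of their standard representations.

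\begin{lm}
\label{lm:topology}
The classes $\int_{T^2}q$ for $q\in Q$ identify $\mH^2(\cM,\Z)$ with $Q$. The classes $\int_aq$ and $\int_bq$ identify $\mH^3(\cM,\Z)$ with $Q^{\oplus2}$. The group $\mH^4(\cM,\Z)_1$ is free, with a basis consisting of the classes $\int_{T^2}c_3$.
\end{lm}
\begin{proof}
The suspension of $T^2$ is a wedge of spheres, and $BG$ is 3-connected. So $\cM$ is simply-connected and
\[\pi_2\cM=\pi_4BG,\qquad\pi_3\cM=(\pi_4BG)^{\oplus2}\oplus\pi_5BG,\]
where $\pi_5BG$ is finite. The Hurewicz map is an isomorphism in degree 2 and is surjective in degree 3. Hence $\mH^j(\cM,\Z)$ embeds in $\Hom(\pi_j\cM,\Z)$ for $j=2,3$. The listed classes give all such homomorphisms, which proves the first two claims.

Consider the fibration $\Omega G(\C)\rightarrow\cM\rightarrow\Map(S^1\vee S^1,BG)$. The base is 2-connected, and its third homology $(\pi_4BG)^{\oplus2}$ is torsion-free. By Bott's theorem the fiber has no odd homology. The Serre spectral sequence shows that $\mH_3(\cM,\Z)$ embeds in the third homology of the base. So $\mH^4(\cM,\Z)$ is torsion-free.

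The classes $\int_{T^2}c_3$ form a basis of $\mH^4_1$. It remains to see that a rational combination of them is integral only if its coefficients are integers. For a factor $\SL_n$ with $n\geq3$ consider the map
\[\bP^2(\C)\rightarrow\Omega\mathrm{SU}(3)\rightarrow\Omega G(\C)\rightarrow\cM\]
adjoint to the inclusion of the 5-skeleton $\Sigma\bP^2(\C)\subset\mathrm{SU}(3)$. The suspension of $c_3$ generates $\mH^5(\mathrm{SU}(3),\Z)$. So the class $\int_{T^2}c_3$ of this factor takes the value $\pm1$ on $\bP^2(\C)$, and the classes of the other factors vanish on it.
\end{proof}

\subsection{Transgression}

The transgression map
\[\tau\colon\mH^m(\B_\bullet G,\cK_3)\rightarrow\mH^m(\B_\bullet\L^2G,\G_m)\]
of \cite[Section 4.5]{Saf} is the pullback along the evaluation map, followed by the residues in $s$ and $t$. After restriction to $G^U$ the double residue is the projection
\[\partial\colon\cK_3^U=\cK_3\oplus\cK_2^{\oplus2}\oplus\cK_1\rightarrow\cK_1=\G_m.\]

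Suppose that $x\in\mH^m(U\times\B_\bullet G^U,\cK_3)$ comes from a motivic class under the map $\Z(3)[3]\rightarrow\cK_3$. Then $\partial x$ is the K\"unneth component of this class along the summand $\Z(2)[2]$ of the motive of $U$. Consequently, the topological class of $\partial x$ is, up to sign, the integral over $T^2$ of the Betti realization of the motivic class.

By \cite[Theorem 4.7]{BrD}, restriction to the maximal torus identifies $\mH^2(\B_\bullet G,\cK_2)$ with $Q$. These classes are motivic. Indeed, the fiber of $\Z(2)[2]\rightarrow\cK_2$ is killed by $\Omega_{\G_m}$, while $\Sigma^\infty\cB G$ is 1-effective, so
\[\mH^4(\B_\bullet G,\Z(2))\cong\mH^2(\B_\bullet G,\cK_2)\cong Q.\]
Restricting to the torus, we see that the Betti realization of $q\in Q$ is $q\in\mH^4(BG,\Z)$. For a unit $f\in\cO(U)^\times=\C^\times\times t^\Z\times s^\Z$ define
\[\theta(q\otimes f)=\partial(\{f\}\cdot\ev^*q)\in\mH^2(\B_\bullet\L^2G,\G_m).\]
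For constant $f$ this is the transgression of a central extension of $G$ by $\cK_3$.

\begin{thm}
\label{thm:main}
Let $G$ be a simply-connected semisimple group.
\begin{enumerate}
\item The map $\theta\colon Q\otimes(\C^\times\times t^\Z\times s^\Z)\rightarrow\mH^2(\B_\bullet\L^2G,\G_m)$ is an isomorphism.
\item The map $\tau\colon\mH^3(\B_\bullet G,\cK_3)\rightarrow\mH^3(\B_\bullet\L^2G,\G_m)$ is an isomorphism. The target is free on the classes $\tau(c_3)$, so it is the group of integral $W$-invariant cubic forms.
\end{enumerate}
\end{thm}
\begin{proof}
All $d_i$ are at least 2, so $\mH^2(\cM,\Q)=\mH^2_0$ and $\mH^3(\cM,\Q)=\mH^3_1$.

\proofstep{Part (1)} By Theorem \ref{thm:alldegrees} and Lemma \ref{lm:topology}, the quotient of $\mH^2(\B_\bullet\L^2G,\G_m)$ by $D^2$ is $\mH^3(\cM,\Z)=Q^{\oplus2}$. The Betti classes of $\{t\}$ and $\{s\}$ form the basis of $\mH^1(T^2,\Z)$ dual to $a$ and $b$. So the topological classes of $\theta(q\otimes t)$ and $\theta(q\otimes s)$ are $\pm\int_bq$ and $\pm\int_aq$. Thus $Q\otimes\Z^2$ maps isomorphically onto this quotient.

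For $\lambda\in\C^\times$ the class $\theta(q\otimes\lambda)$ is the product of $\lambda$ with a class in $\mH^2(\B_\bullet G^U,\Z)$ whose realization is $\pm\int_{T^2}q$. It lies in $D^2$, which is an extension of $\mH^2_0\otimes\C^\times$ by $\mH^2(\cM,\Q)/\mH^2(\cM,\Z)$. By Lemma \ref{lm:topology}, the map $Q\otimes\C^\times\rightarrow D^2$ is an isomorphism on torsion subgroups and on the quotients by them. Hence it is an isomorphism.

\proofstep{Part (2)} We have $\mH^3_0=0$ and $\mH^3(\cM,\Q)=\mH^3_1$, so $D^3=0$. By Theorem \ref{thm:alldegrees} the topological class identifies $\mH^3(\B_\bullet\L^2G,\G_m)$ with $\mH^4(\cM,\Z)_1$. The Chern classes $c_3$ are motivic, so the topological class of $\tau(c_3)$ is $\pm\int_{T^2}c_3$. By Lemma \ref{lm:topology} the classes $\tau(c_3)$ form a basis.

In particular, $\tau$ is surjective. By Safronov's theorem its source is a free abelian group of the same finite rank, so $\tau$ is an isomorphism.
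\end{proof}

For example, if $G$ is simple and simply-connected, then $\L^2G$ has a nontrivial gerbal central extension exactly when $G=\SL_n$ with $n\geq3$.

\begin{remark}
Part (2) does not extend to all reductive groups. For $G=\G_m$ Theorem \ref{thm:alldegrees} shows that the gerbal extensions form an infinite cyclic group, whose generator has topological class $(\int_\pt c_1)(\int_ac_1)(\int_bc_1)$. The transgression of $c_1^3$ is $\pm6$ times this generator.
\end{remark}

\begin{remark}
The last paragraph of \cite{Saf} predicts that the determinantal extension comes from the basic cubic form. In its $K$-theoretic form \cite{Sai} that extension is obtained from the double boundary map $K(R\llpar t\rrpar\llpar s\rrpar)\rightarrow\Sigma^2K(R)$ and the determinant, which takes values in \emph{graded} lines \cite{OZ}. Its square forgets the grading and is a gerbal extension in our sense.

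Restrict this square to $\L^2\SL_n$ with $n\geq3$. The Chern character commutes with the boundary maps, and $\mathrm{ch}_3=c_3/2$ when $c_1=0$. So the square has topological class $\pm\int_{T^2}c_3$, and by Theorem \ref{thm:main} it equals $\pm\tau(c_3)$. For $\SL_n$ the prediction therefore holds after squaring. The theorem also shows that $\tau(c_3)$ has no square root among extensions by $\B\G_m$.
\end{remark}

\end{document}
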